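\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\nn}{\mathbb N}
\newcommand{\dd}{\mathbb D}
\newcommand{\bb}{\mathbb B}
\newcommand{\ee}{\mathbb E}
\newcommand{\rnm}{\rr^n\times\rr^m}
\newcommand{\bmoa}{\mathrm{BMOA}}
\newcommand{\lip}{\mathrm{Lip}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Failure of Interpolation between $H^1$ and $H^\infty$\\ on Product Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
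\maketitle

\begin{abstract}
Let $\dd^n$ be the unit polydisc. By theorems of Jones for $n=1$ and of
Kislyakov and Xu for $n=2$, a linear operator bounded on $H^1(\dd^n)$ and on
$H^\infty(\dd^n)$ is bounded on every $H^p(\dd^n)$ in between. This paper shows
that the statement is false for all $n\ge4$. There is an operator, bounded on
both end spaces, which maps a function lying in every $H^p$ with $p<\infty$ to a
function lying in no $H^p$ with $p>1$. In particular,
$(H^1(\dd^n),H^\infty(\dd^n))$ is not $K$-closed in $(L^1,L^\infty)$. The complex
interpolation formula is shown to fail for all $n\ge2$. The results decide the
real interpolation problem on every finite product of balls except the tridisc,
and the complex one on every such product. As an application, corresponding
counterexamples are obtained for the product Hardy and Lipschitz spaces on
$\rnm$ with $n,m\ge2$.

\medskip
\noindent{\it 2020 Mathematics Subject Classification:} Primary 32A35, 46B70;
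Secondary 42B30, 46E35.

\noindent{\it Key words and phrases:} product space; Hardy space; polydisc;
interpolation; $K$-closed couple; Lipschitz function.
\end{abstract}

\section{Introduction}

Hardy spaces on product spaces were developed by Gundy and Stein \cite{gs} and
by Chang and R.~Fefferman \cite{cf1,cf2}. An operator on these spaces is usually
estimated at two exponents and then interpolated. At the lower end of the scale
one tests it on atoms, by the criteria of R.~Fefferman \cite{fe} and of Chang,
Yang and Zhou \cite{cyz}. The interpolation step is available when the upper end
is a Hardy space with finite exponent or product BMO; see \cite{cf2,lin,xu}. These
results do not reach the top of the Hardy scale itself, the space $H^\infty$.

In one complex variable, Jones \cite{j} proved that both the real and the complex
method produce $H^p$ from the couple $(H^1,H^\infty)$. Pisier \cite{p} approached
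this theorem through $K$-closedness, which means that a holomorphic function can
be split into a bounded part and a small part almost as efficiently as a
measurable function. Bourgain \cite{b} found a proof for the real method which
applies to subspaces defined by a one-parameter singular integral. Kislyakov and
Xu \cite{kx} combined it with outer functions and proved that $(H^1,H^\infty)$ is
$K$-closed on the bidisc. To the best of our knowledge, the problem has since
remained open on $\dd^n$ for every $n\ge3$; for background and later work, see
\cite{k,kz}. Interpolation formulas are known to fail on the infinite-dimensional
torus \cite{bm}, but this says nothing about a fixed dimension.

The main purpose of this paper is to answer the question in the negative for all
$n\ge4$. We then examine the domains of lower dimension, and apply the
construction to the real-variable product spaces studied in \cite{cyz}.

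We first fix some notation. Let $\bb_m$ be the unit ball of $\cc^m$ and
$\dd\equiv\bb_1$. Throughout, $D\equiv\bb_{m_1}\times\cdots\times\bb_{m_s}$ is a
finite product of balls, and $X$ is the product of the corresponding spheres, with
its invariant probability measure $\sigma$. For $p\in[1,\infty)$, the space
$H^p(D)$ is the closure of the holomorphic polynomials in $L^p(X)$, and
$H^\infty(D)\equiv H^1(D)\cap L^\infty(X)$. Their elements are identified with
holomorphic functions on $D$, and $H^p(D)=H^1(D)\cap L^p(X)$. The orthogonal
projection $P$ onto $H^2(D)$ is bounded on $L^p(X)$ for $p\in(1,\infty)$; see
\cite{kv,r1,r2}. We write $\bmoa(D)\equiv P(L^\infty(X))$, with the quotient norm.
This Banach space represents the dual of $H^1(D)$, and it is contained in $H^p(D)$
for every $p<\infty$.

\begin{defn}
For a compatible couple $(A_0,A_1)$ of Banach spaces and $t>0$, let
$$K(t,f;A_0,A_1)\equiv\inf\{\|f_0\|_{A_0}+t\|f_1\|_{A_1}:\ f=f_0+f_1\}.$$
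The couple $(H^{p_0}(D),H^\infty(D))$ is called \emph{$K$-closed} if there is a
constant $C$ such that
$$K(t,f;H^{p_0},H^\infty)\le C\,K(t,f;L^{p_0},L^\infty)
\quad\text{for all }f\in H^{p_0}(D)\text{ and }t>0.$$
\end{defn}

We denote the real and complex interpolation spaces by $(\cdot,\cdot)_{\theta,r}$
and $[\cdot,\cdot]_\theta$; see \cite{bl}. A $K$-closed couple satisfies
$(H^{p_0},H^\infty)_{\theta,p}=H^p$ for $1/p=(1-\theta)/p_0$.

\begin{defn}
A \emph{block} is either the bidisc $\dd^2$ or a ball $\bb_m$ with $m\ge2$. We
denote by $\beta(D)$ the largest number of disjoint blocks that can be formed from
the factors of $D$, that is,
$$\beta(D)\equiv\#\{i:m_i\ge2\}+\big\lfloor\#\{i:m_i=1\}/2\big\rfloor.$$
\end{defn}

Thus $\beta(\dd^n)\ge2$ exactly when $n\ge4$. Our main result is as follows.

\begin{thm}\label{t1}
Let $\beta(D)\ge2$ and $q\in[1,\infty)$. Then there exist a linear operator $T$
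and a function $f\in\bmoa(D)$ such that
\begin{enumerate}
\item[\rm(i)] $T$ is bounded from $H^1(D)$ to $H^q(D)$ and from $H^\infty(D)$ to
$H^\infty(D)$;
\item[\rm(ii)] $Tf\notin H^p(D)$ for every $p>q$.
\end{enumerate}
\end{thm}

So the bound on $H^\infty$ need not improve the target exponent at all, even for
functions in $\bmoa$.

\begin{cor}\label{c1}
Let $\beta(D)\ge2$, for example $D=\dd^n$ with $n\ge4$, and let $p_0\in[1,\infty)$.
\begin{enumerate}
\item[\rm(i)] For no $p\in(p_0,\infty)$ is $H^p(D)$ an interpolation space for
$(H^{p_0}(D),H^\infty(D))$.
\item[\rm(ii)] There is a function in $\bmoa(D)$ which belongs to none of the
spaces $(H^{p_0},H^\infty)_{\theta,r}$ and $[H^{p_0},H^\infty]_\theta$ with
$\theta\in(0,1)$ and $r\in[1,\infty]$.
\item[\rm(iii)] The couple $(H^{p_0}(D),H^\infty(D))$ is not $K$-closed.
\end{enumerate}
\end{cor}

Theorem \ref{t1} is deduced from the next result. It provides polynomials that are
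exponentially integrable and yet almost orthogonal to the whole unit ball of
$H^\infty(D)$.

\begin{thm}\label{t2}
Let $\beta(D)\ge2$. There exist positive constants $c$, $\delta$ and $C$ such that,
for every integer $N\ge2$, some holomorphic polynomial $F_N$ of degree at most
$C2^N$ satisfies
$$\|F_N\|_2\ge c,\qquad\int_Xe^{\delta|F_N|}\,d\sigma\le C$$
and
$$|\la\psi,F_N\ra|\le CN^{-1/2}\|\psi\|_\infty\quad\text{for all }\psi\in H^\infty(D).$$
\end{thm}

The idea is easiest to see on $\dd^4$. Let $u_k$ be a homogeneous polynomial of
degree $2^k$ in two variables which peaks on the circle $z_1=z_2$, and let
$$h(z)=\sum_{k=1}^{N-1}u_k(z_1,z_2)\,u_{N-k}(z_3,z_4).$$
The summands live on almost disjoint sets, each of measure about $2^{-N}$. Hence
every $L^p$ norm with $1<p<\infty$ treats $h$ as a function of height one. However,
all these sets contain the torus $\{z_1=z_2,\ z_3=z_4\}$. A holomorphic function
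close to $h$ in $L^2$ inherits about $N$ large Fourier coefficients on this torus,
so its supremum is at least of order $\sqrt N$. A sum of random rotations of $h$
then spreads the example over the whole boundary.

Restriction of Hardy spaces to the diagonal goes back to Rudin \cite{r1}; see also
Horowitz and Oberlin \cite{ho}. Curc\u a \cite{cu} used traces to obstruct complex
interpolation of Sobolev spaces with an $L^\infty$ endpoint. Summing random
translates is a device from Stein's work \cite{st}. Theorem \ref{t1}, Corollary
\ref{c1} and Theorem \ref{t2} are proved in Section 2.

The products with $\beta(D)\le1$ are $\bb_m$ and $\dd\times\bb_m$, where $m\ge1$,
and $\dd^3$. The following theorem shows that the two interpolation methods can
behave differently there.

\begin{thm}\label{t3}
\begin{enumerate}
\item[\rm(i)] Let $D\ne\dd$, $p_0\in[1,\infty)$, $\theta\in(0,1)$ and
$1/p=(1-\theta)/p_0$. Then $[H^{p_0}(D),H^\infty(D)]_\theta$ is a proper subspace
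of $H^p(D)$.
\item[\rm(ii)] Let $D=\bb_m$ or $D=\dd\times\bb_m$, and $p_0\in(1,\infty)$. Then
$(H^{p_0}(D),H^\infty(D))$ is $K$-closed.
\end{enumerate}
\end{thm}

\begin{rem}
Part (ii) follows by the methods of \cite{b,kx}, and we include its proof only to
complete the classification. By part (i) and Jones's theorem, the complex
interpolation formula holds on $D$ if and only if $D=\dd$. For
$p_0\in(1,\infty)$, Corollary \ref{c1} and part (ii) decide the real interpolation
formula and $K$-closedness for every $D$ other than $\dd^3$. We do not settle these
two questions for the tridisc.
\end{rem}

We now turn to the real-variable spaces. Let $H^1(\rnm)$ be the Chang--Fefferman
Hardy space, as in \cite{cyz}. For $0\le i\le n$ and $0\le j\le m$, let
$R_{ij}\equiv R_i^{(1)}R_j^{(2)}$ be the product of the Riesz transforms in the two
factors, where the index $0$ stands for the identity. Each $R_{ij}$ is bounded from
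$H^1(\rnm)$ to $L^1(\rnm)$; see \cite{fe,cyz}. The counterpart of the $H^\infty$
norm is
$$\|f\|_{H^\infty(\rnm)}\equiv\sum_{i=0}^n\sum_{j=0}^m\|R_{ij}f\|_\infty,
\qquad f\in L^2(\rnm).$$
Following \cite[Definition 1.4]{cyz}, we denote by $\|W\|_{\lip(1,1)}$ the least
constant $C$ such that
$$|W(x,y)-W(x,\tilde y)-W(\tilde x,y)+W(\tilde x,\tilde y)|
\le C|x-\tilde x|\,|y-\tilde y|$$
for all $x,\tilde x\in\rr^n$ and $y,\tilde y\in\rr^m$.

\begin{thm}\label{t4}
Let $n,m\ge2$.
\begin{enumerate}
\item[\rm(i)] There is a bounded linear operator $T$ on $H^1(\rnm)$ such that
$$\|Tf\|_{H^\infty(\rnm)}\le C\|f\|_{H^\infty(\rnm)}$$
for all $f\in H^1\cap L^2$ for which the right side is finite. For no
$p\in(1,\infty)$ does an estimate $\|Tf\|_p\le C_p\|f\|_p$ hold on this class of
functions.
\item[\rm(ii)] There are $c>0$ and smooth functions $W_N$, $N\ge2$, supported in a
fixed cube, such that $\sup_N\|\nabla_x\nabla_yW_N\|_p<\infty$ for every
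$p\in[1,\infty)$, while
$$\|\nabla_x\nabla_y(W_N-W)\|_2\ge c$$
for every locally integrable $W$ with $\|W\|_{\lip(1,1)}\le c\sqrt N$.
\end{enumerate}
\end{thm}

Part (ii) shows that Lipschitz truncation, which underlies the interpolation
theorem of DeVore and Scherer \cite{ds}, has no analogue for mixed gradients.
Theorem \ref{t3} and Theorem \ref{t4} are proved in Section 3.

We end this section with some conventions. Let $\nn\equiv\{1,2,\dots\}$,
$\zz_+\equiv\nn\cup\{0\}$ and $t_+\equiv\max\{t,0\}$. The symbols $\ls$, $\gs$ and
$\sim$ hide positive constants which may depend on dimensions and exponents, but
not on $N$, $k$, $\nu$ or the functions involved. We write $\chi_A$ for the
characteristic function of $A$ and $\la f,g\ra\equiv\int f\cdot\overline g$, also
for vector-valued functions.

\section{Proofs of Theorem 1.1, Corollary 1.1 and Theorem 1.2}

The first two lemmas do not involve holomorphy, and both are used again in
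Section 3.

\begin{lem}\label{l21}
For $i=1,2$, let $(Y_i,\sigma_i)$ be a measure space and $a_i:Y_i\to\zz_+$ a
measurable function with $\sigma_i(\{a_i=j\})\ls2^{-j}$ for all $j\in\zz_+$. For
$N\ge2$, let
$$\Theta_N(y_1,y_2)\equiv\sum_{k=1}^{N-1}2^{-(k-a_1(y_1))_+}\,2^{-(N-k-a_2(y_2))_+}.$$
Then
\begin{equation}\label{theta}
\int\Theta_N^2\,e^{\Theta_N/2}\ls N2^{-N}.
\end{equation}
\end{lem}

\begin{proof}
Let $d\equiv a_1+a_2-N$. Substituting $j=k-a_1$ and summing over all integers, we
obtain
$$\Theta_N\le\sum_{j\in\zz}2^{-j_+-(-j-d)_+}=(|d|+3)\,2^{\min\{d,0\}}.$$
The set on which $d$ takes a given value $d\ge-N$ has measure
$\ls(N+d+1)2^{-N-d}$. Hence the integral in \eqref{theta} is at most a constant
times
$$\sum_{d\ge0}(d+3)^2e^{d/2}(N+d+1)2^{-N-d}+\sum_{d<0}(|d|+3)^2\,4^d\,N2^{-N-d}.$$
Since $e^{1/2}<2$, both sums are $\ls N2^{-N}$.
\end{proof}

In the next lemma, $\tau$ is a random measure-preserving map of a space $\Omega$,
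in one of the following two situations.
\begin{enumerate}
\item[(A)] $\Omega=\Omega_0=X$, and $\tau$ is distributed by the Haar measure of
$U(m_1)\times\cdots\times U(m_s)$.
\item[(B)] $\Omega=\rr^{n+m}$, and $\tau$ is the translation by a vector uniformly
distributed in $[0,1]^{n+m}$. The functions $h$ and $b$ below are supported in a
fixed cube, and $\Omega_0$ is a fixed cube containing the supports of all
$h\circ\tau$ and $b\circ\tau$.
\end{enumerate}
In both situations,
\begin{equation}\label{tau}
\ee\,\Phi(\tau x)\le\int_\Omega\Phi
\quad\text{for all }x\in\Omega\text{ and all measurable }\Phi\ge0.
\end{equation}

\begin{lem}\label{l22}
Let $N\ge2$, and let $h$ and $b$ be bounded functions on $\Omega$ with values in a
fixed finite-dimensional Hilbert space. Assume that $|h|+|b|\ls\Theta_N$ for some
nonnegative function $\Theta_N$ satisfying \eqref{theta}, and that
$\operatorname{Re}\la h,b\ra\gs N2^{-N}$. Let $J\equiv\lceil2^N/N\rceil$. Then there
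are signs $\epsilon_1,\dots,\epsilon_J$ and values $\tau_1,\dots,\tau_J$ of $\tau$
such that
$$F\equiv\sum_{j=1}^J\epsilon_j\,h\circ\tau_j\quad\text{and}\quad
B\equiv\sum_{j=1}^J\epsilon_j\,b\circ\tau_j$$
satisfy, with $\delta>0$ independent of $N$,
\begin{equation}\label{fb}
\int_{\Omega_0}\big(e^{\delta|F|}+e^{\delta|B|}\big)\ls1
\quad\text{and}\quad\operatorname{Re}\la F,B\ra\gs1.
\end{equation}
Moreover, $\widetilde B\equiv B\chi_{\{|B|\le(4/\delta)\log N\}}$ satisfies
\begin{equation}\label{trunc}
\|\widetilde B\|_\infty\ls\log N\quad\text{and}\quad
\|B-\widetilde B\|_1+\|B-\widetilde B\|_2\ls N^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Choose all $\epsilon_j$ and $\tau_j$ independently, with $\epsilon_j$ uniform on
$\{-1,1\}$. Notice that $1\le JN2^{-N}\le2$. Let $\phi$ be one of the real
coordinates of $h$ or $b$. There is $t_0>0$, independent of $N$, such that
$t_0|\phi|\le\Theta_N/2$. We use the inequality $\cosh t\le1+t^2e^{|t|}$, together
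with \eqref{tau} and \eqref{theta}. For every $x\in\Omega$, this gives
$$\ee\exp\Big(\pm t_0\sum_{j=1}^J\epsilon_j\phi(\tau_jx)\Big)
=\big[\ee\cosh(t_0\phi(\tau x))\big]^J\le(1+CN2^{-N})^J\ls1.$$
Let $\delta$ be $t_0$ divided by the number of real coordinates, and let $Z$ be the
integral in \eqref{fb}. By convexity of the exponential function, $\ee Z\ls1$.

Let $Y\equiv\operatorname{Re}\la F,B\ra$. The independence of the signs gives
$\ee Y=J\operatorname{Re}\la h,b\ra\ge c_0$ for some constant $c_0>0$. By the
H\"older inequality,
$$|Y|\ls\Big[\int_{\Omega_0}\big(|F|^4+|B|^4\big)\Big]^{1/2}\ls Z^{1/2}.$$
Thus $\ee(|Y|\chi_{\{Z>A\}})\ls A^{-1/2}$ for all $A>0$. For a sufficiently large
constant $A$, it follows that $\ee(Y\chi_{\{Z\le A\}})\ge c_0/2$. Some outcome
therefore has $Z\le A$ and $Y\ge c_0/2$, which is \eqref{fb}.

Where $B\ne\widetilde B$, we have
$|B|^2\ls e^{\delta|B|/2}\le N^{-2}e^{\delta|B|}$. Since $\Omega_0$ has finite
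measure, this yields \eqref{trunc}.
\end{proof}

We next construct the peak polynomials on a single block.

\begin{lem}\label{l23}
Let $E$ be a block, and let $(Y,\sigma)$ be its torus or sphere. There exist a point
$\omega\in Y$, a function $a:Y\to\zz_+$ defined almost everywhere, strictly
increasing positive integers $M_k\ls2^k$, and homogeneous holomorphic polynomials
$u_k$ of degree $M_k$, $k\in\nn$, with the following properties.
\begin{enumerate}
\item[\rm(i)] $\sigma(\{a=j\})\ls2^{-j}$, $|u_k|\le1$ and $|u_k|\ls2^{-(k-a)_+}$.
\item[\rm(ii)] $\|u_k^2\|_p\sim2^{-k/p}$ for every $p\in[1,\infty)$. In particular,
$\|u_k\|_2^2\sim2^{-k}$.
\item[\rm(iii)] For $f\in H^1(E)$, let $\ell_k(f)$ be the coefficient of
$\zeta^{M_k}$ in the Taylor series of $\zeta\mapsto f(\zeta\omega)$. Then
$\la f,u_k\ra=\|u_k\|_2^2\,\ell_k(f)$ and $\ell_j(u_k)=\delta_{jk}$.
\end{enumerate}
\end{lem}

\begin{proof}
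If $E=\dd^2$, let $\omega\equiv(1,1)$, $M_k\equiv2^k$, $\rho(z)\equiv|z_1-z_2|$ and
$$u_k(z)\equiv\frac1{M_k+1}\sum_{j=0}^{M_k}z_1^jz_2^{M_k-j}.$$
Then $\|u_k\|_2^2=(M_k+1)^{-1}$. Summing the geometric series gives
$|u_k|\ls(2^k\rho)^{-1}$. Also $|u_k-z_2^{M_k}|\le M_k\rho$, so that $|u_k|\ge1/2$
where $\rho\le1/(2M_k)$.

If $E=\bb_m$ with $m\ge2$, let $\omega\equiv(1,0,\dots,0)$ and
$$M_k\equiv k+\lfloor2^{k/(m-1)}\rfloor,\qquad
\rho(z)\equiv(1-|z_1|^2)^{m-1},\qquad u_k(z)\equiv z_1^{M_k}.$$
Then $M_k^{m-1}\sim2^k$, the function $\rho$ is uniformly distributed on $[0,1]$,
and $\|u_k\|_2^2=\binom{M_k+m-1}{m-1}^{-1}$; see \cite[Section 1.4]{r2}. Moreover,
$$|u_k|\le\exp\big(-M_k\rho^{1/(m-1)}/2\big)\ls(2^k\rho)^{-1},$$
and $|u_k|\ge1/2$ where $1-|z_1|^2\le1/(2M_k)$.

In both cases, let $a$ be the largest $j\in\zz_+$ with $\rho\le2^{-j}$, and let
$a\equiv0$ where $\rho>1$. Then $\rho>2^{-a-1}$, and (i) follows. The upper bound in
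(ii) follows from $|u_k|\le1$ and $\|u_k\|_2^2\sim2^{-k}$. The lower bound holds
because $|u_k|\ge1/2$ on a set of measure $\sim2^{-k}$. Finally, (iii) follows from
the orthogonality of the monomials and $u_k(\omega)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
After reordering the factors, write $D=E\times E'\times D''$, where $E$ and $E'$ are
blocks and $D''$ may be absent. Apply Lemma \ref{l23} to both blocks, and mark the
objects belonging to $E'$ with a prime. Define
$$h(z,z',z'')\equiv\sum_{k=1}^{N-1}u_k(z)\,u'_{N-k}(z').$$
The summands are orthogonal, so $\|h\|_2^2\sim N2^{-N}$. By Lemma \ref{l23}(i), we
have $|h|\ls\Theta_N$, with $\Theta_N$ as in Lemma \ref{l21}.

Let $\psi\in H^\infty(D)$, and write
$$\psi(\zeta\omega,\eta\omega',0)=\sum_{i,j\ge0}c(i,j)\,\zeta^i\eta^j,
\qquad(\zeta,\eta)\in\dd^2.$$
This function is bounded by $\|\psi\|_\infty$, and hence
$\sum_{i,j}|c(i,j)|^2\le\|\psi\|_\infty^2$. By Lemma \ref{l23}(iii),
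$$\la\psi,h\ra=\sum_{k=1}^{N-1}\|u_k\|_2^2\,\|u'_{N-k}\|_2^2\;c(M_k,M'_{N-k}).$$
The pairs $(M_k,M'_{N-k})$ are distinct, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{key}
|\la\psi,h\ra|\ls2^{-N}\sqrt N\,\|\psi\|_\infty.
\end{equation}

Apply Lemma \ref{l22} in situation (A) with $b=h$, and let $F_N\equiv F=B$. This is
a holomorphic polynomial of degree $\ls2^N$, and \eqref{fb} gives the first two
estimates of the theorem. Since $\psi\circ\tau_j^{-1}$ belongs to $H^\infty(D)$ and
has the same norm as $\psi$, \eqref{key} yields
$$|\la\psi,F_N\ra|\le\sum_{j=1}^J|\la\psi\circ\tau_j^{-1},h\ra|
\ls J2^{-N}\sqrt N\,\|\psi\|_\infty\ls N^{-1/2}\|\psi\|_\infty.$$
This proves Theorem \ref{t2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For $\nu\in\nn$, take $N=4^\nu$, and let $\widetilde B_\nu$ be the truncation of
$F_N$ given by Lemma \ref{l22}. Set $L_\nu(f)\equiv\la f,\widetilde B_\nu\ra$. By
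\eqref{trunc} and Theorem \ref{t2},
\begin{equation}\label{lnu}
|L_\nu(f)|\ls\nu\|f\|_1\ \text{ on }H^1(D),\qquad
|L_\nu(f)|\ls2^{-\nu}\|f\|_\infty\ \text{ on }H^\infty(D).
\end{equation}
Since $PF_N=F_N$, we also have $\|P\widetilde B_\nu-F_N\|_2\ls4^{-\nu}$. Thus, for
all large $\nu$,
$$L_\nu(P\widetilde B_\nu)=\|P\widetilde B_\nu\|_2^2\gs1,
\qquad\|P\widetilde B_\nu\|_{\bmoa}\ls\nu.$$
The norms of the functionals $\nu^2L_\nu$ on $\bmoa(D)$ are therefore unbounded. By
the uniform boundedness principle, there is $f\in\bmoa(D)$ such that
\begin{equation}\label{ubp}
|L_\nu(f)|\ge\nu^{-2}\quad\text{for infinitely many }\nu.
\end{equation}

Let $g_\nu\equiv2^{\nu/q}u_\nu^2$, where $u_\nu$ belongs to the first block. By
Lemma \ref{l23}, $\|g_\nu\|_\infty\le2^\nu$ and
$\|g_\nu\|_p\sim2^{\nu(1/q-1/p)}$ for $p\in[1,\infty)$. Define
$$T\phi\equiv\sum_{\nu=1}^\infty\nu^{-3}L_\nu(\phi)\,g_\nu.$$
By \eqref{lnu}, this series converges absolutely in operator norm, both from
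$H^1(D)$ to $H^q(D)$ and from $H^\infty(D)$ to $H^\infty(D)$. This gives (i).

The homogeneous part of $Tf$ of degree $2M_\nu$ is $\nu^{-3}L_\nu(f)g_\nu$. Taking a
homogeneous part is an average of rotations with unimodular coefficients, so it
does not increase any $L^p$ norm. Hence
$$\|Tf\|_p\gs\sup_\nu\nu^{-3}|L_\nu(f)|\,2^{\nu(1/q-1/p)}.$$
By \eqref{ubp}, the right side is infinite for $p\in(q,\infty)$. This gives (ii) and
finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Take $q=p_0$ in Theorem \ref{t1}. Then $T$ is bounded on $H^{p_0}(D)$ and on
$H^\infty(D)$, but does not map $H^p(D)$ into itself for any $p\in(p_0,\infty)$.
This proves (i). Part (iii) follows, because $K$-closedness would make $H^p(D)$ a
real interpolation space.

For (ii), take $T$ and $f$ from Theorem \ref{t1} with $q=1$. Each space in (ii) is
contained in $(H^1,H^\infty)_{\theta,\infty}$. The operator $T$ maps this space into
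$(L^1,L^\infty)_{\theta,\infty}=L^{1/(1-\theta),\infty}(X)$, which is contained in
$L^p(X)$ for $1<p<1/(1-\theta)$. So $f$ belongs to none of these spaces.
\end{proof}

\section{Proofs of Theorem 1.3 and Theorem 1.4}

To prove Theorem \ref{t3}, we need two lemmas. The first is a form of the classical
restriction theorem from Hardy spaces to Bergman spaces; compare \cite{ho}. We give
a direct proof.

\begin{lem}\label{l31}
In the notation of Lemma \ref{l23}, for all $p_0\in[1,\infty)$ and
$f\in H^{p_0}(E)$,
$$\sum_{k\in\nn}2^{-k}|\ell_k(f)|^{p_0}\ls\|f\|_{p_0}^{p_0}.$$
\end{lem}

\begin{proof}
By the H\"older inequality, it suffices to find functions $w_k\ge0$ on $Y$ such that
$$|\ell_k(f)|\le\int_Y|f|w_k\,d\sigma,\qquad\int_Yw_k\,d\sigma\ls1,\qquad
\sum_{k\in\nn}2^{-k}w_k\ls1.$$

Let $E=\bb_m$. The sets $A_k\equiv\{a=k\}$ are disjoint and have measure
$2^{-k-1}$, and $|u_k|\sim1$ on $A_k$. Each $A_k$ is invariant under rotations of the
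individual coordinates, so the monomials remain orthogonal on it. Thus
$\int_{A_k}f\,\overline{u_k}\,d\sigma=\ell_k(f)\int_{A_k}|u_k|^2\,d\sigma$, and we
may take $w_k\equiv C2^k\chi_{A_k}$.

Let $E=\dd^2$ and $M\equiv2^k$. Write the points of the torus as
$(e^{is},e^{i(s+t)})$ with $s,t\in[-\pi,\pi]$. Then
$$\int_{-\pi}^\pi f(e^{is},e^{i(s+t)})e^{-iMs}\,\frac{ds}{2\pi}
=\sum_{j=0}^Mc_je^{ijt},\qquad\text{where }\ \sum_{j=0}^Mc_j=\ell_k(f).$$
Let $V_M$ be the de la Vall\'ee Poussin kernel. Its Fourier coefficients equal $1$
on $[-M,M]$ and vanish outside $[-2M,2M]$, and $|V_M(t)|\ls M(1+M|t|)^{-2}$.
Integrating the displayed identity against $V_M(t)(1-e^{4iMt})\,dt/(2\pi)$
therefore gives $\ell_k(f)$. The functions
$$w_k\equiv|V_M(t)(1-e^{4iMt})|\ls2^k\min\{2^k|t|,\,(2^k|t|)^{-2}\}$$
have the required properties.
\end{proof}

For the second lemma, let $D=\dd\times\bb_m$. Then $P=P_1P_2$, where $P_1$ is the
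Riesz projection on the circle and $P_2$ is the Szeg\H o projection on the sphere
$S$. The operator $P_2$ is a Calder\'on--Zygmund operator for the nonisotropic
metric; see \cite{kv} and \cite[Chapter 6]{r2}. We use two standard consequences.
First, $P_2$ is of weak type $(1,1)$. Second, for $\phi\in L^1(S)$ and $\lambda>0$,
there are a set $O\subset S$ and a decomposition $\phi=\phi_0+\phi_1$ with
\begin{equation}\label{cz}
|\phi_0|\ls\lambda,\qquad
\|\phi_0\|_1+\lambda\,\sigma(O)+\int_{S\setminus O}|P_2\phi_1|\,d\sigma\ls\|\phi\|_1.
\end{equation}
If $\|\phi\|_1>\lambda$, one takes $\phi_0=0$ and $O=S$. With a fixed system of
dyadic cubes, the decomposition depends measurably on parameters. The following
argument is due to Kislyakov and Xu \cite{kx}.

\begin{lem}\label{l32}
Let $D=\dd\times\bb_m$, $q\in(1,\infty)$ and $g\in L^q(X)$. Suppose that
$\|g\|_1\le\alpha$ and $\|Pg\|_q\le\gamma$, where $\alpha,\gamma>0$. Then there is
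$\widetilde g\in L^q(X)$ with $P\widetilde g=Pg$, $\|\widetilde g\|_1\ls\alpha$ and
$\|\widetilde g\|_q\ls\gamma$.
\end{lem}

\begin{proof}
Define $\lambda$ by $\lambda^{q-1}\alpha=\gamma^q$, and apply \eqref{cz} in the second
variable. This gives $g=g_0+g_1$ and a set $O\subset X$ such that, with
$G\equiv P_2g_1$,
$$\|g_0\|_q\ls\gamma,\qquad
\|g_0\|_1+\lambda\,\sigma(O)+\int_{X\setminus O}|G|\,d\sigma\ls\alpha.$$
Moreover, $\sigma(\{|G|>t\})\ls\alpha/t$ for all $t>0$. The function
$F\equiv P_1G=Pg-Pg_0$ satisfies $\|F\|_q\ls\gamma$.

Let $u\equiv(\log(|G|/\lambda))_+$ and $q'\equiv q/(q-1)$. The weak type estimate
gives $\|u\|_{q'}^{q'}\ls\alpha/\lambda$. Let $v$ be the conjugate function of $u$
in the first variable, and let $\Phi\equiv e^{-u+iv}$. Then $\Phi$ is
antiholomorphic in the first variable, $|\Phi|=\min\{1,\lambda/|G|\}$, and
$$\|1-\Phi\|_{q'}\le\|u-iv\|_{q'}\ls(\alpha/\lambda)^{1/q'}=\alpha/\gamma.$$
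Set
$$\widetilde g\equiv g_0+\Phi G+(1-\Phi)F=g_0+F+\Phi\,(G-F).$$
The function $\Phi\,(G-F)$ has only negative frequencies in the first variable.
Hence $P\widetilde g=Pg_0+F=Pg$. Since $|\Phi G|\le\min\{|G|,\lambda\}$, integrating
separately over $O$ and its complement gives $\|\Phi G\|_1\ls\alpha$, and then
$\|\Phi G\|_q\ls\gamma$. Finally, $\|(1-\Phi)F\|_q\ls\gamma$, and
$\|(1-\Phi)F\|_1\ls\alpha$ by the H\"older inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
(i) Write $D=E\times D'$, where $E$ is a block and $D'$ may be absent. The map
$f\mapsto f(\cdot,0)$ is a contraction from $H^r(D)$ to $H^r(E)$ for all
$r\in[1,\infty]$. We extend $\ell_k$ to $H^1(D)$ by composing with this map. By Lemma
\ref{l31} and the Bessel inequality,
$$\big\|\{2^{-k/p_0}\ell_k(f)\}_k\big\|_{\ell^{p_0}}\ls\|f\|_{p_0}
\quad\text{and}\quad\big\|\{\ell_k(f)\}_k\big\|_{\ell^2}\le\|f\|_\infty.$$
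Let $1/r\equiv1/p+\theta/2$. Complex interpolation of weighted sequence spaces
\cite[Section 5.5]{bl} gives
\begin{equation}\label{cx}
\big\|\{2^{-k/p}\ell_k(f)\}_k\big\|_{\ell^r}\ls\|f\|_{[H^{p_0},H^\infty]_\theta}.
\end{equation}
For $f_N\equiv\sum_{k=1}^N2^{k/p}u_k$, the left side of \eqref{cx} equals
$N^{1/p+\theta/2}$. On the other hand, $p>1$, so Lemma \ref{l23}(i) gives
$|f_N|\ls2^{\min\{a,N\}/p}$ and
$$\|f_N\|_p^p\ls\sum_{j\ge0}2^{-j}2^{\min\{j,N\}}\ls N.$$
The two norms are thus not equivalent. Since $[L^{p_0},L^\infty]_\theta=L^p$, the
space $[H^{p_0},H^\infty]_\theta$ embeds continuously in $H^p(D)$. By the open
mapping theorem, this embedding is not onto.

(ii) Averaging over the circle reduces the case $D=\bb_m$ to the case
$D=\dd\times\bb_m$. Let $q\equiv p_0/(p_0-1)$, $f\in H^{p_0}(D)$ and $t>0$. By the
Hahn--Banach theorem, there is a linear functional $\Lambda$ on $H^{p_0}(D)$ such
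that
$$\Lambda(f)=K(t,f;H^{p_0},H^\infty)\quad\text{and}\quad
|\Lambda(\phi)|\le\min\{\|\phi\|_{p_0},\,t\|\phi\|_\infty\}
\ \text{ for all }\phi\in H^{p_0}(D).$$
Write $\Lambda=\la\cdot,F\ra$ with $F\in H^q(D)$ and $\|F\|_q\ls1$. The bounded
functions that annihilate the kernel of $P$ in $L^q(X)$ are exactly those in
$H^\infty(D)$. By duality, the $L^1$ distance from $F$ to this kernel is at most $t$.
So there is $g\in L^q(X)$ with $Pg=F$ and $\|g\|_1\le2t$. Lemma \ref{l32} provides
$\widetilde g$ with $P\widetilde g=F$, $\|\widetilde g\|_1\ls t$ and
$\|\widetilde g\|_q\ls1$. For any measurable decomposition $f=f_0+f_1$, we conclude
that
$$K(t,f;H^{p_0},H^\infty)=\la f,\widetilde g\ra\ls\|f_0\|_{p_0}+t\|f_1\|_\infty.$$
This finishes the proof of Theorem \ref{t3}.
\end{proof}

In the real-variable setting, the diagonal is replaced by a hyperplane. A bounded
curl-free field has a bounded tangential trace on it, and the next lemma makes this
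quantitative. We write $x=(x',t)\in\rr^{n-1}\times\rr$, and set
$Q\equiv[0,1]^{n-1}$ and $e_k(x')\equiv\sin(2^{k+1}\pi x_1)$.

\begin{lem}\label{l33}
Let $n\ge2$. There are real vector fields $b_k$ and real functions
$U_k\in C_c^\infty(\rr^n)$, $k\in\nn$, all supported in
$[-1,2]^{n-1}\times[-2^{-k},2^{-k}]$, such that $|b_k|+|\nabla U_k|\ls1$ and
\begin{equation}\label{trace}
2^k\la v,b_k\ra=\int_Qv_1(x',0)\,e_k(x')\,dx'
\end{equation}
for every smooth curl-free field $v=(v_1,\dots,v_n)$ on $\rr^n$. Moreover,
$2^k\la\nabla U_j,b_k\ra=\delta_{jk}/2$.
\end{lem}

\begin{proof}
Let $\phi(t)\equiv\int_Qv_1(x',t)e_k(x')\,dx'$. We have
$\partial_tv_1=\partial_1v_n$, and $e_k$ vanishes when $x_1\in\{0,1\}$. Hence
$\phi'(t)=-\int_Qv_n(x',t)\,\partial_1e_k(x')\,dx'$. Substitute this into the identity
$$\phi(0)=2^k\int_0^{2^{-k}}\phi(t)\,dt-\int_0^{2^{-k}}(1-2^kt)\,\phi'(t)\,dt.$$
We obtain \eqref{trace} with
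$$b_k(x',t)\equiv\chi_Q(x')\,\chi_{(0,2^{-k})}(t)\,
\big(e_k(x'),\,0,\dots,0,\,2^{-k}(1-2^kt)\,\partial_1e_k(x')\big).$$
Choose real functions $\eta\in C_c^\infty((-1,2)^{n-1})$ and
$\kappa\in C_c^\infty((-1,1))$ with $\eta=1$ near $Q$ and $\kappa(0)=1$. Set
$$U_k(x',t)\equiv-(2^{k+1}\pi)^{-1}\cos(2^{k+1}\pi x_1)\,\eta(x')\,\kappa(2^kt).$$
The support and size conditions are clear. Since $\partial_1U_j(x',0)=e_j(x')$ on
$Q$, the last assertion follows from \eqref{trace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Apply Lemma \ref{l33} in $\rr^n$ and in $\rr^m$, and mark the objects in $\rr^m$ with
a prime. Define the $n\times m$ matrix fields
$$h\equiv\sum_{k=1}^{N-1}\nabla U_k\otimes\nabla U'_{N-k},\qquad
b\equiv\sum_{k=1}^{N-1}b_k\otimes b'_{N-k}.$$
Then $\la h,b\ra=(N-1)2^{-N-2}$. On $[-1,2]^{n-1}\times[-1,1]$, let $a_1$ be the
largest $j\in\zz_+$ with $|t|\le2^{-j}$, and define $a_2$ in the same way in the
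second factor. Then $|h|+|b|\ls\Theta_N$, where the function $\Theta_N$ of Lemma
\ref{l21} is extended by zero. Let $F_N$, $B_N$ and $\widetilde B_N$ be given by Lemma
\ref{l22} in situation (B). We have $F_N=\nabla_x\nabla_yW_N$, where $W_N$ is a finite
sum of tensor products of $C_c^\infty$ functions and is supported in a fixed cube. By
\eqref{fb},
\begin{equation}\label{euc}
\operatorname{Re}\la F_N,B_N\ra\gs1\quad\text{and}\quad
\|F_N\|_p+\|B_N\|_p\ls1\ \text{ for every }p\in[1,\infty).
\end{equation}

Let $\mathcal V$ be the space of bounded matrix fields $V=(V_{ij})$ such that, in the
sense of distributions, $(V_{ij})_i$ is curl-free in $x$ for every $j$ and
$(V_{ij})_j$ is curl-free in $y$ for every $i$. If $V\in\mathcal V$ is smooth, we
apply \eqref{trace} first in $x$ and then in $y$, and obtain
$$\la V,b\ra=2^{-N}\sum_{k=1}^{N-1}\int_Q\int_{Q'}V_{11}(x',0,y',0)\,
e_k(x')\,e'_{N-k}(y')\,dy'\,dx'.$$
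The functions $e_k\otimes e'_{N-k}$ are orthogonal on $Q\times Q'$, so
$|\la V,b\ra|\le2^{-N}\sqrt N\,\|V\|_\infty$. By mollification, this holds for all
$V\in\mathcal V$. Since $\mathcal V$ is translation invariant, summing over the $J$
translates gives
\begin{equation}\label{euckey}
|\la V,B_N\ra|\ls N^{-1/2}\|V\|_\infty\quad\text{for all }V\in\mathcal V.
\end{equation}

We first prove (ii). If $W$ is locally integrable and $\|W\|_{\lip(1,1)}<\infty$, then
$V\equiv\nabla_x\nabla_yW$ belongs to $\mathcal V$ and
$\|V\|_\infty\ls\|W\|_{\lip(1,1)}$. By \eqref{euc} and \eqref{euckey},
$$1\ls|\la F_N-V,B_N\ra|+|\la V,B_N\ra|
\ls\|\nabla_x\nabla_y(W_N-W)\|_2+N^{-1/2}\|W\|_{\lip(1,1)}.$$
This gives (ii) for a sufficiently small $c$.

To prove (i), take $N=4^{n\nu}$ with $\nu\in\nn$, and set
$$L_\nu(f)\equiv\big\la(R_{ij}f)_{i,j\ge1},\,\widetilde B_N\big\ra.$$
By \eqref{trunc}, $|L_\nu(f)|\ls\nu\|f\|_{H^1(\rnm)}$. If $f\in L^2$ has finite
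$H^\infty$ norm, then $(R_{ij}f)_{i,j\ge1}\in\mathcal V$. In this case \eqref{trunc}
and \eqref{euckey} give $|L_\nu(f)|\ls2^{-n\nu}\|f\|_{H^\infty(\rnm)}$.

Choose nonzero Schwartz functions $\varphi_1$ on $\rr^n$ and $\varphi_2$ on $\rr^m$
whose Fourier transforms are supported in $\{1<|\xi|<3/2\}$. Let
$g_\nu(x,y)\equiv2^{n\nu}\varphi_1(2^\nu x)\varphi_2(y)$. By dilation,
$$\|g_\nu\|_{H^1(\rnm)}\sim1,\qquad\|g_\nu\|_{H^\infty(\rnm)}\sim2^{n\nu},\qquad
\|g_\nu\|_p\sim2^{n\nu(1-1/p)}.$$
Hence $Tf\equiv\sum_\nu\nu^{-3}L_\nu(f)g_\nu$ satisfies both endpoint estimates in
(i). The $g_\nu$ have their $x$-frequencies in separated annuli. A dilate of one fixed
smooth Fourier multiplier thus extracts the $\nu$th term, and so
\begin{equation}\label{lp}
\|Tf\|_p\gs\nu^{-3}|L_\nu(f)|\,2^{n\nu(1-1/p)}.
\end{equation}

Finally, let
$$f_\nu\equiv(-\Delta_x)^{1/2}(-\Delta_y)^{1/2}W_N=\sum_{i,j\ge1}R_{ij}(F_N)_{ij}.$$
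This function is a finite sum of tensor products of functions in $H^1(\rr^n)$ and
$H^1(\rr^m)$, and its Fourier transform is bounded and integrable. It therefore lies
in $H^1\cap L^2$ and has finite $H^\infty$ norm. Moreover,
$(R_{ij}f_\nu)_{i,j\ge1}=F_N$. By \eqref{euc} and \eqref{trunc}, we have
$\|f_\nu\|_p\ls1$ for $p\in(1,\infty)$, and $|L_\nu(f_\nu)|\gs1$ for large $\nu$. Now
\eqref{lp} shows that $\|Tf_\nu\|_p\to\infty$, which completes the proof of Theorem
\ref{t4}.
\end{proof}

\begin{rem}
The restriction $n,m\ge2$ is necessary in Theorem \ref{t4}(ii). If $n=1$, one can
apply the classical Lipschitz truncation to $\partial_xW_N(x,\cdot)$ for each fixed
$x$, and then integrate in $x$. As in Theorem \ref{t1}, the counterexample needs two
separate factors, each of which carries a lower-dimensional trace.
\end{rem}

\begin{thebibliography}{99}

\bibitem{bm} F. Bayart and M. Masty\l o, {\it Interpolation of the Hardy spaces of
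Dirichlet series,} J. Funct. Anal. 277 (2019), 786--805.

\bibitem{bl} J. Bergh and J. L\"ofstr\"om, {\it Interpolation Spaces. An
Introduction,} Springer, Berlin, 1976.

\bibitem{b} J. Bourgain, {\it Some consequences of Pisier's approach to
interpolation,} Israel J. Math. 77 (1992), 165--185.

\bibitem{cyz} D.-C. Chang, D. Yang and Y. Zhou, {\it Boundedness of sublinear
operators on product Hardy spaces and its application,} J. Math. Soc. Japan 62
(2010), 321--353.

\bibitem{cf1} S.-Y. A. Chang and R. Fefferman, {\it A continuous version of duality
of $H^1$ with BMO on the bidisc,} Ann. of Math. (2) 112 (1980), 179--201.

\bibitem{cf2} S.-Y. A. Chang and R. Fefferman, {\it The Calder\'on--Zygmund
decomposition on product domains,} Amer. J. Math. 104 (1982), 455--468.

\bibitem{cu} E. Curc\u a, {\it On the interpolation of the spaces $W^{l,1}(\rr^d)$
and $W^{r,\infty}(\rr^d)$,} Rev. Mat. Iberoam. 40 (2024).

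\bibitem{ds} R. DeVore and K. Scherer, {\it Interpolation of linear operators on
Sobolev spaces,} Ann. of Math. (2) 109 (1979), 583--599.

\bibitem{fe} R. Fefferman, {\it Harmonic analysis on product spaces,} Ann. of Math.
(2) 126 (1987), 109--130.

\bibitem{gs} R. F. Gundy and E. M. Stein, {\it $H^p$ theory for the poly-disc,}
Proc. Nat. Acad. Sci. U.S.A. 76 (1979), 1026--1029.

\bibitem{ho} C. Horowitz and D. M. Oberlin, {\it Restriction of $H^p$ functions to
the diagonal of $U^n$,} Indiana Univ. Math. J. 24 (1975), 767--772.

\bibitem{j} P. W. Jones, {\it $L^\infty$ estimates for the $\bar\partial$ problem in
a half-plane,} Acta Math. 150 (1983), 137--152.

\bibitem{k} S. V. Kislyakov, {\it Interpolation of $H^p$-spaces: some recent
developments,} in: Function Spaces, Interpolation Spaces, and Related Topics (Haifa,
1995), Israel Math. Conf. Proc. 13 (1999), 102--140.

\bibitem{kx} S. V. Kislyakov and Q. Xu, {\it Real interpolation and singular
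integrals,} St. Petersburg Math. J. 8 (1997), 593--615.

\bibitem{kz} S. V. Kislyakov and I. K. Zlotnikov, {\it Interpolation for
intersections of Hardy-type spaces,} Israel J. Math. 239 (2020), 21--38.

\bibitem{kv} A. Kor\'anyi and S. V\'agi, {\it Singular integrals on homogeneous
spaces and some problems of classical analysis,} Ann. Scuola Norm. Sup. Pisa (3) 25
(1971), 575--648.

\bibitem{lin} K.-C. Lin, {\it Interpolation between Hardy spaces on the bidisc,}
Studia Math. 84 (1986), 89--96.

\bibitem{p} G. Pisier, {\it Interpolation between $H^p$ spaces and non-commutative
generalizations. I,} Pacific J. Math. 155 (1992), 341--368.

\bibitem{r1} W. Rudin, {\it Function Theory in Polydiscs,} Benjamin, New York, 1969.

\bibitem{r2} W. Rudin, {\it Function Theory in the Unit Ball of $\cc^n$,} Springer,
New York, 1980.

\bibitem{st} E. M. Stein, {\it On limits of sequences of operators,} Ann. of Math.
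(2) 74 (1961), 140--170.

\bibitem{xu} Q. Xu, {\it Some properties of the quotient space
$L^1(\mathbf T^d)/H^1(D^d)$,} Illinois J. Math. 37 (1993), 437--454.

\end{thebibliography}
\end{document}
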